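# Removing the Auxiliary Ramification in the Relative Deformation Method

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an odd mod $p$ Galois representation valued in a reductive group has a geometric lift, with prescribed local components, whose inertia groups at all auxiliary primes are finite. Hence it has a lift with no auxiliary ramification over a cyclic totally real extension, which can be chosen to leave the residual image and the given local representations unchanged. We assume that the derived group is almost simple, that $p$ is odd and very good, and that local lifts exist. Nothing is assumed about the residual image, and no automorphic forms are used. We also prove a non-geometric version over every number field, and construct representations of level one with Zariski dense image in $F_4$, $E_7$ and $E_8$.

## 1. Introduction

There are two established ways of lifting a mod $p$ Galois representation $\overline\rho$ to characteristic $0$. The first is the cohomological method of Ramakrishna [Ram99], [Ram02], developed in [KLR05], [HR08] and [Pat16] and brought to its present form by Fakhruddin, Khare and Patrikis [FKP21], [FKP22]. It applies to any reductive group, but it introduces ramification at auxiliary primes. The second is due to Khare and Wintenberger [KW09]; see also [BLGGT14], [BG19] and [EGPZ26]. It needs no auxiliary primes. However, it rests on potential automorphy, so it is confined to the groups, residual images and local components for which automorphy lifting theorems are available.

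The local condition at Ramakrishna's primes is of Steinberg type. Khare and Ramakrishna [KR03], Patrikis [Pat17] and Nikoloski [Nik24] showed, in increasing generality, that the lift can be made to ramify at all of these primes. Its inertia groups there are then infinite, and no base change removes them. In the opposite direction, [FKP22, Conjecture D] predicts that an odd irreducible $\overline\rho$ needs no auxiliary primes at all. In this paper we show that the auxiliary ramification can always be removed after a cyclic base change. This is a Galois theoretic counterpart, for general groups, of the level lowering theorem of Skinner and Wiles [SW01].

Let $F$ be a number field and $S$ a finite set of places containing those above $p$ and $\infty$. Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field $k$. Let $G$ be a smooth affine $\mathcal O$-group with $G^0$ split reductive and $G/G^0$ finite étale of order prime to $p$. **Throughout, the derived group $G^{\rm der}$ of $G^0$ is almost simple, and $p$ is odd and very good for it.** For $\mathrm{GL}_n$ with $n\ge 2$ this means $p\nmid 2n$. For the exceptional groups $p\ge7$ suffices.

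Fix a continuous $\overline\rho:\Gamma_{F,S}\to G(k)$ and a lift $\mu:\Gamma_{F,S}\to (G/G^{\rm der})(\mathcal O)$ of its multiplier. Let $R_v^{\square,\mu}$ be the local lifting ring at $v$ with multiplier $\mu$.

**Assumptions 1.1.**

- $F$ is totally real and $\overline\rho$ is odd: every complex conjugation fixes a subspace of $\mathrm{Lie}(G^{\rm der}_k)$ whose dimension is that of the flag variety.
- For each finite $v\in S$ with $v\nmid p$, we are given an irreducible component $C_v$ of $\operatorname{Spec}R_v^{\square,\mu}[1/p]$.
- For each $v\mid p$, we are given an irreducible component $C_v$ of the generic fiber of a potentially semistable or potentially crystalline quotient of $R_v^{\square,\mu}$, of fixed inertial type and regular Hodge type.

**Theorem A** (see §5.1). *Under Assumptions 1.1 there are a finite extension $\mathcal O'$ of $\mathcal O$ and a finitely ramified lift $\rho:\Gamma_F\to G(\mathcal O')$ of $\overline\rho$, with multiplier $\mu$, such that:*

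1. *for each finite $v\in S$, the restriction $\rho|_{\Gamma_v}$ lies on $C_v$;*
2. *$\rho(I_w)$ is finite for every prime $w\notin S$;*
3. *at each finite place of $S$, and at each other ramified prime, $\rho$ is a formally smooth point of the generic fiber of the relevant local lifting ring;*
4. *the Zariski closure of the image of $\rho$ contains $G^{\rm der}$.*

*Moreover, there is a totally real cyclic extension $F'/F$ of $p$-power degree such that $\rho|_{\Gamma_{F'}}$ is unramified outside $S$. It can be chosen completely split at $S$ and linearly disjoint from any given finite extension of $F$.*

In particular, if the $C_v$ are potentially crystalline above $p$ and potentially unramified elsewhere, then $\rho$ has potentially good reduction everywhere.

Without conditions at $p$, the field and the complex conjugations can be arbitrary.

**Theorem B** (see §5.2). *Let $F$ be any number field, and suppose that $R_v^{\square,\mu}[1/p]\ne0$ for all finite $v\in S$. This is automatic for $\mathrm{GL}_n$. Then $\overline\rho$ has a finitely ramified lift satisfying (2) and (4). It becomes unramified outside $S$ over a cyclic extension of $p$-power degree, completely split at $S$ and linearly disjoint from any given finite extension of $F$.*

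For $\mathrm{GL}_n$ and all $p$, Luo [Luo26a] recently proved that a finitely ramified lift always exists. He conjectures that a semisimple $\overline\rho$ has a lift unramified outside $S$ [Luo26b, Conjecture 1.1]. For number fields and $p\nmid 2n$, Theorem B proves this after a cyclic base change, without semisimplicity. In that generality the base change is necessary, by [Luo26b, Theorem 1.7].

**Theorem C** (see §5.3). *Let $G$ be split, simple and adjoint with $-1$ in its Weyl group, for instance of type $G_2$, $F_4$, $E_7$ or $E_8$. Let $p$ be odd and very good. There are infinitely many real cyclic fields $F'/\mathbb Q$, split at $p$, which admit a representation $\Gamma_{F'}\to G(\overline{\mathbb Q}_p)$ that has Zariski dense image, is crystalline and Hodge–Tate regular above $p$, and is unramified at every other prime.*

Geometric representations with these monodromy groups, with further ramification allowed, were constructed in [Yun14] and [Pat16].

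We now describe the proof. Finite inertia cannot be introduced by $p$-adic successive approximation, because nontrivial roots of unity stay away from $1$. We therefore run the whole lifting method over $k[[t]]$, where $1+t$ plays the role of a root of unity of very large order $p^a$. At a Steinberg prime, Frobenius and inertia then lie in one root group. Such a commuting pair deforms, with a parameter $D$, to a pair in a torus. If $y$ is the inertial coordinate, the Steinberg locus lies in $y^2D=0$, while inertia has order $p$ on the locus
$$y^2D=(\zeta_p-\zeta_p^{-1})^2/4 .$$
Once ramification has been forced, so that $y\neq0$, the first equation cuts out the Steinberg locus alone. We let $a$ tend to infinity and patch. The equations with $\zeta_{p^a}$ and $\zeta_p$ are then small perturbations of a proper intersection in characteristic $p$, and so they have a solution.

Section 3 combines the doubling method of [KLR05], the relative deformation theory of [FKP21], and the shrinking in Shafarevich's theorem on solvable groups [NSW08, §§9.5–9.6]. Its plan, including an initial lift in characteristic $p$ and the use of primes with diagonal inertia, is the one carried out for $\mathrm{GL}_n$ in [Luo26a]. We give full proofs because we need general $G$, equal characteristic throughout, and bounds independent of $a$. The new argument is in §4. It is modeled on Thurston's orbifold Dehn filling, and it borrows from Taylor's comparison of unipotent and semisimple types [Tay08] and from patching at one-dimensional primes [SW99], [Pan22]. We obtain no bound on $[F':F]$, and we do not address the vanishing of the Bloch–Kato Selmer group of $\rho$.

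## 2. Notation

We write $\Gamma_v\supset I_v$ for the decomposition and inertia groups at $v$, and $q_v$ for the norm of a finite place. When we choose a prime by the Chebotarev theorem, we also choose its decomposition group. We write $V^*$ for the Tate dual of $V$, $\ell$ for length, and $\widehat H$ for the formal group of a smooth group $H$.

The center of $G^{\rm der}$ is étale of order prime to $p$. So lifts with multiplier $\mu$ correspond bijectively to lifts of the projection to $G/Z(G^0)$, both locally and globally. In §§2–4 and the appendix we therefore assume that **$G^0$ is adjoint**, and we drop $\mu$. Let $\mathfrak g$ be its Lie algebra and $d=\dim\mathfrak g$. As $p$ is very good, $\mathfrak g_k$ is a simple Lie algebra and an absolutely irreducible $G^0$-module, and $\mathfrak g$ has a perfect invariant symmetric form $\langle\ ,\ \rangle$.

Put
$$\Lambda=k[[t]],\qquad \mathfrak g_r=\mathfrak g\otimes\Lambda/t^r,\qquad \widehat G_n=\ker\big(G(\Lambda)\to G(\Lambda/t^n)\big).$$
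For $r\le n$ we identify $\mathfrak g_r$ with $\widehat G_n/\widehat G_{n+r}$, writing $Y\mapsto1+t^nY$. The form identifies $\mathfrak g_r^*$ with $\mathfrak g_r(1)$. Simplicity of $\mathfrak g_k$ gives $[\widehat G_i,\widehat G_j]=\widehat G_{i+j}$, and shows that the $\widehat G_1$-invariants of $\mathfrak g_r$ are $t^{r-1}\mathfrak g_r$. In particular, a subgroup of $\widehat G_1/\widehat G_n$ which surjects onto $\widehat G_1/\widehat G_2$ is the whole group.

Fix a split maximal torus $T$ with Lie algebra $\mathfrak t$, root groups $U_\beta$ and root spaces $\mathfrak u_\beta$. Fix a set $\mathcal T$ of regular cocharacters which reduces to a basis of $X_*(T)/p$. Fix a finite set $\mathcal X$ of $G^0(\mathcal O)$-conjugates of Chevalley root vectors which spans $\mathfrak g$. Each $X\in\mathcal X$ comes with a maximal torus, a root $\alpha$, a root homomorphism $u_X$, and a map $\varphi_X:\mathrm{SL}_2\to G$. When discussing $X$, roots are taken with respect to that torus.

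Let $K=F(\overline\rho,\mu_p)$ and $K_\infty=K(\mu_{p^\infty})$. Fix a generator of $\mu_p$. For a prime $w$ with $q_w\equiv1 \pmod p$, let $\sigma_w$ be a Frobenius lift, and let $\tau_w\in I_w$ multiply the $p$-th roots of a uniformizer by that generator. These elements generate the maximal pro-$p$ quotient of $\Gamma_w$, subject to $\sigma_w\tau_w\sigma_w^{-1}=\tau_w^{q_w}$. For an $\mathbb F_p[\Gamma_w]$-module $V$, an element $Y\in V^{\Gamma_w}$ and a character $\chi:\Gamma_w\to\mathbb F_p$, the local pairing, with a suitable global sign, is
$$\langle\chi Y,\psi\rangle_w=\chi(\tau_w)\langle Y,\psi(\sigma_w)\rangle-\chi(\sigma_w)\langle Y,\psi(\tau_w)\rangle.\tag{2.1}$$
We use Poitou–Tate duality and the Greenberg–Wiles formula as in [NSW08, §§8.6–8.7].

## 3. The lifting method in characteristic $p$

### 3.1. Local conditions

**Definition 3.1.** A *local condition* at $v\in S$ is a nonzero quotient $R_v$ of $R_v^\square$ which is reduced, $\mathcal O$-flat, equidimensional and stable under $\widehat G$-conjugation. We put $d_v=\dim R_v-1$ and $\overline R_v=(R_v/\varpi)_{\rm red}$.

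In §3 and §4.1 we fix local conditions at all $v\in S$, including the infinite places, such that
$$\sum_{v\in S}(d_v-d)=0.\tag{3.1}$$
The ring $\overline R_v$ is reduced and equidimensional. By the Cohen–Gabber theorem [ILO14, Exposé IV], it is finite and generically étale over a subring $k[[z_1,\dots,z_{d_v}]]$. Fix $u_v\in R_v$, nonzero in $\overline R_v$, such that $\overline R_v[1/u_v]$ is étale over this subring. After an unramified extension of $\mathcal O$, there is a local $k$-algebra map $\xi_v:\overline R_v\to\Lambda$ with $\xi_v(u_v)\neq0$. From now on $k$ is fixed.

Let $c_0$ be the constant of Lemma A.2. By Burnside's theorem, the $\Lambda$-span of $\operatorname{Ad}\widehat G_1$ contains $t^{c_1}\operatorname{End}(\mathfrak g_\Lambda)$ for some $c_1$. Put
$$c=c_0+c_1+1,\qquad m=c+1,\qquad N=3m.$$
After substituting $t^N$ for $t$, we may assume that $\xi_v$ is the closed point modulo $t^N$.

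Let $a$ be a large integer. **A quantity is called bounded if it is bounded independently of $a$.** Galois representations in §3 and §4.1 are only needed modulo $t^{2a}$.

We use three kinds of local families $\rho_v(\mathbf y)$. Each is given by power series in parameters $\mathbf y\in(t\Lambda)^{d_v}$.

*Places of $S$.* For large $e$, Hensel's lemma extends $z_i\mapsto\xi_v(z_i)+t^ey_i$ to a map $\overline R_v\to\Lambda[[\mathbf y]]$. We take it congruent to $\xi_v$ modulo $t^N\xi_v(u_v)$. Thus $u_v$ has constant valuation on the resulting family.

*Toral primes of type $\lambda\in X_*(T)$.* Here $w\notin S$ splits in $K$, and $q_w\equiv1\pmod{p^a}$. The parameters are $g\in\prod_\beta\widehat U_\beta$ and $s\in\widehat T$, and
$$\sigma_w\mapsto gsg^{-1},\qquad\tau_w\mapsto g\lambda(1+t)g^{-1}.$$

*Steinberg primes of type $X\in\mathcal X$.* Here $w\notin S$ splits in $K$. The parameters are $g\in\prod_{\beta\ne\alpha}\widehat U_\beta$, $s\in\widehat{\ker\alpha}$ and two scalars $x,y$, and
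$$\sigma_w\mapsto g\,s\,u_X(x)g^{-1},\qquad\tau_w\mapsto g\,u_X(y)g^{-1}.$$

In the last two cases $d_w=d$, and we regard the family as a family of representations of $\mathbb Z_p^2$.

The partial derivatives at $\mathbf y$ give a linear map $J_{\mathbf y}$ from $\Lambda^{d_v}$ to the $\mathfrak g_\Lambda$-valued cocycles. Let $Z(\mathbf y)$ be the saturation of its image. We call $\mathbf y$ *$b$-smooth* if $J_{\mathbf y}$ is injective and its image contains $t^bZ(\mathbf y)$.

Modulo $t^{2a}$, the representations of $\mathbb Z_p^2$ and the cocycles in $Z(\mathbf y)$ factor through $\Gamma_w$. At a Steinberg prime this holds because $\tau_w^p\mapsto1$ throughout the family. At a toral prime it holds because $(1+t)^{p^a}=1+t^{p^a}$ and $\phi(\tau_w^{p^a})=(\tau_w-1)^{p^a-1}\phi(\tau_w)$.

For each $X$, fix $s_X\in\widehat G_N\cap\ker\alpha$ with $\beta(s_X)\ne1$ for all $\beta\neq\pm\alpha$, and put $\sigma_X=s_Xu_X(t^N)$. Fix also $s_1\in\widehat T(\Lambda)$ with $\beta(s_1)\ne1$ for all $\beta$.

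**Lemma 3.2.** *The module $Z(\mathbf y)$ contains the coboundaries. There is an integer $b\geq 1$, independent of $a$, such that the following points are $b$-smooth:*

1. *all points at places $v\in S$; here $Z(\mathbf y)$ is the module of continuous derivations $\overline R_v\to\Lambda$ at $\mathbf y$;*
2. *all toral points with type in $\mathcal T$, and the toral point $(1,s_1)$ of any type;*
3. *the Steinberg points $(1,s_X,t^N,y)$; when $y=0$,*
$$Z=\{\phi:\ \phi(\sigma_w)\in X^\perp,\ \phi(\tau_w)\in\Lambda X\}.$$

*Proof.* In (1), the derivations form a saturated module of cocycles. It contains the coboundaries because $\overline R_v$ is stable under conjugation. Evaluation on the $z_i$ embeds it in $\Lambda^{d_v}$, and the partial derivatives span $t^e\Lambda^{d_v}$.

In the other two cases, conjugation by $T$, respectively $TU_\alpha$, preserves the subfamily $g=1$. Hence the image of $J_{\mathbf y}$ contains the coboundaries, and it is the $g$-conjugate of the image at $g=1$. Record a cocycle by its values at $(\sigma_w,\tau_w)$. In the toral case the image at $g=1$ is spanned by
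$$(Y,0)\quad(Y\in\mathfrak t),\qquad\big((1-\beta(s))Y,\ (1-\beta\lambda(1+t))Y\big)\quad(Y\in\mathfrak u_\beta).\tag{3.2}$$
This gives (2).

In the Steinberg case the parameter $y$ contributes $(0,X)$. The first components of the other partial derivatives do not depend on $y$. They span the sum of $\Lambda X$, $\ker d\alpha$, $\Lambda(xH_\alpha-x^2X)$ and $(1-\sigma_w)\bigoplus_{\beta\neq\pm\alpha}\mathfrak u_\beta$, where $H_\alpha$ is the coroot. At the stated points this sum has finite index in $X^\perp$, which gives (3). ∎

We fix $b$, taking it also larger than the valuations of all $\beta(s_1)-1$, and of all $\beta(s_X)-1$ with $\beta\ne\pm\alpha$.

**Lemma 3.3.** *Let $\mathbf y$ be $b$-smooth, $r\ge1$ and $n\ge r+2b$.*

1. *Every $\mathbf y'\equiv\mathbf y\pmod{t^{r+b}}$ is $b$-smooth, and $Z(\mathbf y')\equiv Z(\mathbf y)\pmod{t^r}$.*
2. *A $\mathfrak g_r$-valued cocycle $\phi$ lies in $Z(\mathbf y)/t^r$ if and only if $(1+t^n\phi)\rho_v(\mathbf y)$ is $\widehat G_n$-conjugate, modulo $t^{n+r}$, to $\rho_v(\mathbf y')$ for some $\mathbf y'\equiv\mathbf y\pmod{t^{n-b}}$.*

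*Proof.* Write $J_{\mathbf y}=UB$, where the columns of $U$ are a basis of $Z(\mathbf y)$ and $t^bB^{-1}$ is integral. In (1) we have $J_{\mathbf y'}B^{-1}\equiv U\pmod{t^r}$, which proves both assertions. For (2), if $\mathbf h\equiv0\pmod{t^{n-b}}$, Taylor's formula gives
$$\rho_v(\mathbf y+\mathbf h)\equiv(1+J_{\mathbf y}\mathbf h)\rho_v(\mathbf y)\pmod{t^{n+r}}.$$
Now use that $Z(\mathbf y)$ is saturated and contains the coboundaries. ∎

**Definition 3.4.** An *admissible lift of level $n$*, for $N\le n\le a$, consists of the following data:

- a finite set $S'\supset S$, with each $w\in S'\setminus S$ a toral or Steinberg prime of a given type;
- a lift $\rho:\Gamma_{F,S'}\to G(\Lambda/t^n)$ of $\overline\rho$;
- for each $v\in S'$, a $b$-smooth point $\mathbf y_v$ and an element $g_v\in\widehat G_1$ with $\rho|_{\Gamma_v}=g_v\rho_v(\mathbf y_v)g_v^{-1}\bmod t^n$.

We require that $\rho(\Gamma_{K_\infty})=\widehat G_1/\widehat G_n$ and that every $\lambda\in\mathcal T$ occurs as a type. Primes with type in $\mathcal T$ are called *marked*.

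For $r\le n$, let $L_{r,v}$ be the image of $\operatorname{Ad}(g_v)Z(\mathbf y_v)$ in $H^1(\Gamma_v,\mathfrak g_r)$. These subgroups define a Selmer group $\mathrm{Sel}_r\subset H^1(\Gamma_{F,S'},\mathfrak g_r)$ and a dual Selmer group $\mathrm{Sel}_r^*$.

### 3.2. Doubling method

Let $1\to V\to\widetilde H\to H\to1$ be an extension of finite groups, with $V$ an $\mathbb F_p$-vector space. Suppose we are given $\theta:\Gamma_{F,S'}\to H$ and local lifts $\theta_v:\Gamma_v\to\widetilde H$ for $v\in S'$. Choose a continuous set-theoretic lift of $\theta$, with $2$-cocycle $\epsilon$, and write its restriction to $\Gamma_v$ as $b_v\theta_v$. For $\psi\in H^1(\Gamma_{F,S'},V^*)$ we may write $\epsilon\cup\psi=d\eta$, since $H^3(\Gamma_{F,S'},\mu_p)=0$. Define the *obstruction* by
$$o(\psi)=\sum_{v\in S'}\operatorname{inv}_v(b_v\cup\psi-\eta).$$

By reciprocity this does not depend on the choices. It is functorial in the extension. Its value on $\psi$ is unchanged if we add primes with unramified local lifts. Twisting each $\theta_v$ by a cocycle $z_v$ subtracts $\sum_v\langle z_v,\psi\rangle_v$.

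If $o=0$, then $\theta$ has a lift to $\widetilde H$ on $\Gamma_{F,S'}$ whose restrictions are $V$-conjugate to the $\theta_v$. Indeed, on locally trivial classes $o$ is the Poitou–Tate pairing with $[\epsilon]$, so some lift exists. Computing $o$ with this lift, the Poitou–Tate sequence shows that its local discrepancies come from a global class.

The following observation is the mechanism of [FKP21].

**Lemma 3.5.** *Let $\rho$ be admissible of level $n\ge2r$. The obstruction to lifting $\rho\bmod t^{n+1-r}$ to level $n+1$, with the given local lifts, vanishes on every class killed by $t^{r-1}$.*

*Proof.* Let $o'$ be the obstruction to lifting $\rho$ from level $n$ to level $n+r$. Reduction maps that extension of groups to ours, and acts on the kernels $\mathfrak g_r$ as multiplication by $t^{r-1}$. Hence $o(\psi)=o'(t^{r-1}\psi)$. ∎

In the next two statements, $K'\supset K$ is a finite Galois extension of $F$, unramified outside $S'$, such that $\Gamma_{K'}$ acts trivially on $V$.

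**Lemma 3.6.** *Suppose that $o(\psi)=\sum_i\langle Y_i,\psi(\gamma_i)\rangle$ with $Y_i\in V$ and $\gamma_i\in\Gamma_{K'}$. Then there are distinct primes $w_i\notin S'$, with $\sigma_{w_i}=\gamma_i$ on any prescribed finite Galois extension, and a lift $\widetilde\theta$ of $\theta$ with the following properties. It is unramified outside $S'\cup\{w_i\}$, it is $V$-conjugate to $\theta_v$ at each $v\in S'$, and $\widetilde\theta(\tau_{w_i})=Y_i$.*

*Proof.* Choose $w_i$ split in $K'$, with $\psi(\sigma_{w_i})=\psi(\gamma_i)$ for all $\psi\in H^1(\Gamma_{F,S'},V^*)$. At $w_i$, twist an unramified local lift by a homomorphism sending $\tau_{w_i}$ to $Y_i$. By (2.1), the new obstruction vanishes on the classes unramified at all $w_i$. By local duality, it is therefore cancelled by further unramified twists at the $w_i$. ∎

**Proposition 3.7.** *Let $\Omega\supset K'$ be finite Galois over $F$ and unramified outside $S'$. Let $W\subset S'\setminus S$ consist of primes split in $K'$, and let $z_w\in V$, for $w\in W$, satisfy*
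$$\sum_{w\in W}\eta(\tau_w)z_w=0\quad\text{for all }\eta\in\operatorname{Hom}(\operatorname{Gal}(\Omega/K'),\mathbb F_p).\tag{3.3}$$
*Let $\mathcal B$ be a basis of $V$, and for each $Y\in\mathcal B$ let $\gamma_Y\in[\Gamma_{K'},\Gamma_{K'}]$. Then there are a set $W'$ of at most $2|\mathcal B|$ new primes and a class $\phi\in H^1(\Gamma_{F,S'\cup W'},V)$ such that:*

- *$\phi$ is locally trivial on $S'\setminus W$;*
- *$\phi(\sigma_w)=z_w$ and $\phi(\tau_w)=0$ for $w\in W$;*
- *for each $w\in W'$ there is $Y\in\mathcal B$ with $\sigma_w|_\Omega=\gamma_Y|_\Omega$, $\phi(\sigma_w)=0$ and $\phi(\tau_w)=Y$.*

*Proof.* First suppose that $z_w=2a_wY$ for a single $Y\in\mathcal B$, with $a_w\in\mathbb F_p$. Let $E/K'$ be the maximal elementary abelian $p$-extension unramified outside $S'$. Both $\prod_w\tau_w^{a_w}$ and $\gamma_Y$ are trivial on $E\cap\Omega$. So there is a Chebotarev set of primes $\mathfrak q$ of $K'$, split over $F$, with Frobenius $\prod_w\tau_w^{a_w}$ on $E$ and $\gamma_Y$ on $\Omega$.

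For such a $\mathfrak q$, Poitou–Tate duality over $K'$ and (2.1) give a character $\chi_{\mathfrak q}:\Gamma_{K'}\to\mathbb F_p$ with the following properties. It is ramified only at $\mathfrak q$, where $\chi_{\mathfrak q}(\tau_{\mathfrak q})=1$. It has Frobenius value $a_w$ at the chosen prime above each $w\in W$. It is trivial at all other places above $S'$.

Write $\chi_{\mathfrak q}(\mathfrak q')$ for a Frobenius value, and $\overline\kappa$ for the mod $p$ cyclotomic character. Let $g\in\operatorname{Gal}(K'/F)$ with $g\mathfrak q\ne\mathfrak q'$. Reciprocity for ${}^g\chi_{\mathfrak q}\cup\chi_{\mathfrak q'}$ gives
$$\chi_{\mathfrak q'}(g\mathfrak q)=\overline\kappa(g)\,\chi_{\mathfrak q}(g^{-1}\mathfrak q').\tag{3.4}$$
Choose $\mathfrak q_1,\mathfrak q_2,\dots$ over distinct primes of $F$ such that
$$\chi_{\mathfrak q_i}(g\mathfrak q_j)=-\chi_{\mathfrak q_i}(g\mathfrak q_i)\qquad(i<j,\ g\neq1).$$
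These Chebotarev conditions on $\mathfrak q_j$ are independent of each other and of $E\Omega$, because the characters ${}^g\chi_{\mathfrak q_i}$ ramify at distinct primes outside $S'$.

For some $i<j$, the functions $g\mapsto\chi_{\mathfrak q_i}(g\mathfrak q_i)$ and $g\mapsto\chi_{\mathfrak q_j}(g\mathfrak q_j)$ on $g\neq 1$ coincide. Applying (3.4) twice gives
$$\chi_{\mathfrak q_j}(g\mathfrak q_i)=-\overline\kappa(g)\chi_{\mathfrak q_i}(g^{-1}\mathfrak q_i)=-\chi_{\mathfrak q_i}(g\mathfrak q_i).$$
Thus $\chi=\chi_{\mathfrak q_i}+\chi_{\mathfrak q_j}$ is locally trivial at $g\mathfrak q_i$ and $g\mathfrak q_j$ for all $g\ne1$. Choose the Frobenius lifts at $\mathfrak q_i$ and $\mathfrak q_j$ in $\ker\chi$. By the double coset formula, $\phi=\operatorname{cor}_{K'/F}(\chi Y)$ has the required properties.

In general, treat the elements of $\mathcal B$ in turn and add the resulting classes. After each turn, add the two new primes to $S'$ and the fields cut out by the ${}^g\chi$ to $\Omega$. Their compositum is linearly disjoint from $\Omega$ over $K'$ and unramified at $W$, so (3.3) persists. Later primes split in it, since the $\gamma_Y$ lie in the commutator subgroup. So the classes do not interfere with each other. ∎

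### 3.3. Enlarging the image

**Proposition 3.8.** *There is an admissible lift of level $N$ with $|S'|$ bounded.*

*Proof.* Let $P=\widehat G_1/\widehat G_N$, let $P_i$ be the image of $\widehat G_i$, and let $\Delta=\operatorname{Gal}(K/F)$ act on $P$ through $\overline\rho$.

We use a variant of the Host–Kra cube groups. Let $I$ be a finite set. For $\emptyset\ne J\subset I$ and $g\in P$, let $g^J$ be the function on subsets of $I$ which equals $g$ on those containing $J$ and $1$ on the others. Let $P(I)_i$ be the group generated by the $g^J$ with $g\in P_{\max(i,|J|)}$. Put $P(I)=P(I)_1$ and $H_i(I)=P(I)/P(I)_i$.

Since $[g^J,h^{J'}]=[g,h]^{J\cup J'}$, this is a central filtration. In the notation of Lemma A.1, its layers are
$$V_i(I)=P(I)_i/P(I)_{i+1}=\mathfrak g_1\otimes_{\mathbb F_p}\mathrm{Pol}_i(I).$$
Indeed, the natural map from right to left is onto, and it is injective because the corresponding indicator functions are linearly independent.

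Call $g^J\in P(I)$ *basic* if $g$ has the form $u_X(x)$, or $\lambda(1+t)$ with $\lambda\in\mathcal T$. The basic elements of the first kind span every layer. A contraction $(B_j)_{j\in I'}$ gives a surjection $P(I)\to P(I')$, by restricting functions to unions of the $B_j$. It respects the filtrations and the action of $\Delta$. It sends basic elements to basic or trivial ones, and every basic element is the image of one.

We prove by induction on $i$ that, for every $I$, there is a homomorphism $\theta:\Gamma_{F,S'}\to H_i(I)\rtimes\Delta$ over $\Delta$, with $|S'|$ bounded, such that:

- (a) at each $v\in S$ it is $P(I)$-conjugate to $\Gamma_v\to\Delta$;
- (b) each $w\in S'\setminus S$ splits in $K$, and $(\theta(\sigma_w),\theta(\tau_w))$ is $P(I)$-conjugate to the image of $(1,e_w)$, where $e_w$ is basic or trivial, and $q_w\equiv1\pmod{p^a}$ if $e_w$ is of the second kind;
- (c) every basic element outside $P(I)_i$ is some $e_w$.

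These properties survive contraction. By (c) and the Frattini argument, $\theta(\Gamma_{K_\infty})=H_i(I)$. The case $i=1$ is trivial. For the inductive step we start from a much larger $I$ and contract twice. The sizes required do not depend on $a$.

Properties (a) and (b) supply local lifts to $H_{i+1}(I)\rtimes\Delta$. Restricting the obstruction to inflated classes gives an element of the dual of $H^1(H_i(I)\rtimes\Delta,V_i(I)^*)$. By inflation–restriction, this functor of $I$ is an extension of $H^1(\Delta,\mathfrak g_1^*)^\vee\otimes\mathrm{Pol}_i(I)$ by a quotient of $H_i(I)^{\rm ab}\otimes V_i(I)$. The group $H_i(I)^{\rm ab}$ is filtered by quotients of the layers. So the functor is shrinkable by Lemma A.1. After a contraction, the obstruction vanishes on the classes which are trivial on $\ker\theta$.

The obstruction therefore has the form $\sum_Y\langle Y,\psi(\gamma_Y)\rangle$ with $\gamma_Y\in\ker\theta$. Here $Y$ runs over the basic elements of $P(I)_i\setminus P(I)_{i+1}$, and we may take $\gamma_Y=1$ for those of the second kind. Lemma 3.6 gives a lift $\widetilde\theta$ and a set $W$ of new primes, with the required congruences. All conditions now hold, except that $z_w=\widetilde\theta(\sigma_w)\in V_i(I)$ may be nonzero for $w\in W$.

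Contract again, using Lemma A.1, so as to kill
$$\sum_{w\in W}\widetilde\theta(\tau_w)\otimes z_w\in H_{i+1}(I)^{\rm ab}\otimes V_i(I).$$
Then (3.3) holds for $K'=K$ and the field $\Omega$ cut out by $\widetilde\theta$. Apply Proposition 3.7 to the $-z_w$, with a basis of basic elements of the first kind and with all $\gamma_Y=1$. Twisting $\widetilde\theta$ by the resulting class completes the induction.

Finally take $i=N$ and $|I|=1$, and compose with $P\rtimes\Delta\to G(\Lambda/t^N)$. Discard the primes with $e_w=1$. Since $\sigma_X\equiv1\pmod{t^N}$, all local restrictions come from points listed in Lemma 3.2. ∎

Let $\rho$ be admissible, and put $\Omega_\rho=K_\infty(\rho)$. At a marked prime we have $\rho(\tau_w)=h\lambda(1+t)h^{-1}$, where $h\in\widehat G_1$ is determined by the data. Call a class $\psi$ with values in $\mathfrak g_r$ or $\mathfrak g_r^*$ *pinned* if $\psi(\tau_w)\perp\operatorname{Ad}(h)\mathfrak t$ at every marked prime. Selmer classes are pinned by (3.2). By (2.1), so are all classes orthogonal to $L_{r,w}$ at the marked primes.

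**Lemma 3.9.** *Let $\psi$ be pinned, and let $Y\in\mathfrak g_\Lambda$ be nonzero modulo $t$. If $t^i\langle Y,\psi(\gamma)\rangle=0$ in $\Lambda/t^r$ for all $\gamma\in\Gamma_{\Omega_\rho}$, then $t^{i+c}\psi=0$.*

*Proof.* The $\Lambda$-span of $\psi(\Gamma_{\Omega_\rho})$ is stable under $\widehat G_1$, so it is killed by $t^{i+c_1}$. Hence the restriction of $t^{i+c_1}\psi$ to $\Gamma_{K_\infty}$ is a cocycle of $\widehat G_1/\widehat G_n$. The identity
$$\psi(h^{-1}\tau h)=h^{-1}\big(\psi(\tau)+(\tau-1)\psi(h)\big)$$
shows that this cocycle satisfies the hypothesis of Lemma A.2. So $t^{i+c_1+c_0}\psi$ restricts to zero on $\Gamma_{K_\infty}$. The kernel of this restriction is killed by $t$, because the $\widehat G_1$-invariants of $\mathfrak g_r$ are. ∎

**Proposition 3.10.** *For each fixed $n\ge N$ and all large $a$, there is an admissible lift of level $n$ with $|S'|$ bounded, all of whose local points are among those of Lemma 3.2.*

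*Proof.* Let $\rho$ be such a lift of level $n$. We lift $\rho\bmod t^{n+1-m}$ to level $n+1$, with $V=\mathfrak g_m$ and $K'=K(\rho\bmod t^m)$. Choose an $\mathbb F_p$-basis $\mathcal B$ of $V$ consisting of elements $Y=xX$ with $X\in\mathcal X$.

By Lemma 3.9, a pinned class which vanishes on $\Gamma_{\Omega_\rho}$ is killed by $t^{m-1}$. The obstruction vanishes on such classes by Lemma 3.5. It is therefore a sum of functionals of two kinds:

- $\psi\mapsto\langle\operatorname{Ad}(h)Y,\psi(\tau_w)\rangle$, with $w$ marked and $Y\in\mathfrak t\otimes\Lambda/t^m$;
- $\psi\mapsto\langle Y,\psi(\gamma_Y)\rangle$, one for each $Y\in\mathcal B$, with $\gamma_Y\in\Gamma_{\Omega_\rho}$.

By (2.1), we cancel those of the first kind by changing the parameter $s$ at the marked primes.

Since $\sigma_X\in\widehat G_{2m}=[\widehat G_m,\widehat G_m]$, we can multiply $\gamma_Y$ by an element of $[\Gamma_{K'},\Gamma_{K'}]$ so that $\rho(\gamma_Y)=\sigma_X$. This does not change $\psi(\gamma_Y)$. Lemma 3.6 now gives a lift $\rho'$ of level $n+1$ and new primes $w$ with
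$$\rho'(\tau_w)=u_X(t^{n+1-m}x),\qquad\rho'(\sigma_w)=z_w\sigma_X,\quad z_w\in V.$$

The image condition holds for $\rho'$, as it can be checked modulo $t^2$. Condition (3.3) holds for $\Omega=K(\rho')$, because $\rho'(\tau_w)$ lies in the commutator subgroup of $\widehat G_m/\widehat G_{n+1}$. Apply Proposition 3.7 to the $-z_w$, using elements of $[\Gamma_{K'},\Gamma_{K'}]$ which $\rho'$ sends to $\sigma_X$, and twist $\rho'$ by the resulting class. Every new prime is then a Steinberg prime with a point as in Lemma 3.2(3). We have added at most $3|\mathcal B|$ primes. ∎

### 3.4. Relative deformation theory

**Lemma 3.11.** *For an admissible lift of level $n$ and $s\le r\le n$, each of the differences*
$$\ell(\mathrm{Sel}_r)-\ell(\mathrm{Sel}_r^*),\qquad\ell(\mathrm{Sel}_r[t^s])-\ell(\mathrm{Sel}_s),\qquad\ell(\mathrm{Sel}^*_r[t^s])-\ell(\mathrm{Sel}^*_s)$$
*has absolute value at most $d$.*

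*Proof.* All global $H^0$ groups here have length at most $d$. The module $Z(\mathbf y_v)/t^r$ is free of rank $d_v$ and contains the coboundaries, so
$$\ell(L_{r,v})-\ell(H^0(\Gamma_v,\mathfrak g_r))=r(d_v-d).$$
The first bound follows from (3.1) and the Greenberg–Wiles formula.

Under $t^{r-s}:\mathfrak g_s\to\mathfrak g_r$, the preimage of $L_{r,v}$ is $L_{s,v}$, by saturation. The same holds for the dual conditions, since $L_{r,v}$ surjects onto $L_{s,v}$. The long exact sequences now show that the kernel and cokernel of $\mathrm{Sel}_s\to\mathrm{Sel}_r[t^s]$ are subquotients of $H^0(\Gamma_F,\mathfrak g_{r-s})$ and $H^0(\Gamma_F,\mathfrak g_s)$. The dual case is identical. ∎

Put $M=2(c+8d+1)$ and $n_0=\max(N,2M+2b)$. Call an admissible lift of level at least $n_0$ *rigid* if $t^{M-4d-1}\mathrm{Sel}_M^*=0$.

We will use the bound
$$\ell\big(H^1(\Gamma_{F,S'},\mathfrak g_M)\big)\le M\big(\dim_k H^1(\Gamma_{F,S},\mathfrak g_1)+d|S'|\big)\tag{3.5}$$
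and its analogue for $\mathfrak g_M^*$.

**Lemma 3.12.** *For a rigid lift of level $n$ with $|S'|$ bounded, the lengths of $\mathrm{Sel}_r$ and $\mathrm{Sel}_r^*$ are bounded, uniformly in $M\le r\le n$.*

*Proof.* Put $j=M-4d-1$. Lemma 3.11 and rigidity give
$$\ell(\mathrm{Sel}_r^*[t^M])\le\ell(\mathrm{Sel}_M^*)+d\le\ell(\mathrm{Sel}^*_j)+2d\le\ell(\mathrm{Sel}_r^*[t^j])+3d.$$
As $M-j>3d$, no element of $\mathrm{Sel}_r^*$ has exact order $t^M$. So $\mathrm{Sel}_r^*=\mathrm{Sel}_r^*[t^M]$, and we conclude by (3.5) and Lemma 3.11. ∎

**Proposition 3.13.** *There is a rigid lift of level $n_0$ with $|S'|$ bounded.*

*Proof.* Start with the lift of Proposition 3.10, and put $i=M/2+c$. If $t^i\mathrm{Sel}_M^*=0$, the lift is rigid. If $t^i\mathrm{Sel}_M=0$, then Lemma 3.11 gives $\ell(\mathrm{Sel}_M^*)\le\ell(\mathrm{Sel}_M^*[t^i])+4d$, and again the lift is rigid.

Otherwise, choose $\phi\in\mathrm{Sel}_M$ and $\psi\in\mathrm{Sel}_M^*$ not killed by $t^i$. Fix $X\in\mathcal X$, and $\gamma_0\in\Gamma_{K_\infty}$ with $\rho(\gamma_0)=\sigma_X$. By Lemma 3.9, the affine functions
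$$\gamma\mapsto t^{M/2}\langle X,\phi(\gamma\gamma_0)\rangle,\qquad\gamma\mapsto t^{M/2}\langle X,\psi(\gamma\gamma_0)\rangle$$
on $\Gamma_{\Omega_\rho}$ are not constant. Each vanishes at most on a coset of a subgroup of index at least $3$. So there is a new prime $w$, split in $K$, with $\rho(\sigma_w)=\sigma_X$, such that $\langle X,\phi(\sigma_w)\rangle$ and $\langle X,\psi(\sigma_w)\rangle$ both have valuation less than $M/2$. Add $w$ to $S'$ as a Steinberg prime with $y=0$.

Let $\mathrm{Sel}^+$ be the Selmer group in which the only condition at $w$ is that the value at $\tau_w$ is a multiple $yX$. Reciprocity against the multiples of $\psi$ gives $y\langle X,\psi(\sigma_w)\rangle=0$. Hence the old Selmer group has colength less than $M/2$ in $\mathrm{Sel}^+$.

By Lemma 3.2(3), the new Selmer group is the kernel of $\phi'\mapsto\langle X,\phi'(\sigma_w)\rangle$ on $\mathrm{Sel}^+$. The class $\phi$ shows that its colength is greater than $M/2$. Thus $\ell(\mathrm{Sel}_M)$ has decreased. By (3.5), the process stops after a bounded number of steps. ∎

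**Proposition 3.14.** *Given a rigid lift of level $n$, there is a rigid lift of level $a$ with the same $S'$ and the same types. The representation and the $g_v$ are unchanged modulo $t^{n-M}$, and the $\mathbf y_v$ are unchanged modulo $t^{n-M-b}$.*

*Proof.* By Lemma 3.5, the obstruction to lifting $\rho\bmod t^{n+1-M}$ to level $n+1$ vanishes on $\mathrm{Sel}_M^*$. It is therefore cancelled by twists in the $L_{M,v}$. Lemma 3.3(2) realizes these twists by moving the $\mathbf y_v$. By Lemma 3.3(1), the new points are $b$-smooth and the $L_{M,v}$ are unchanged. So the new lift is rigid, and we can iterate. ∎

## 4. Producing a lift with finite inertia

### 4.1. Forcing ramification at the Steinberg primes

We need an analogue in characteristic $p$ of the results of [KR03] and [Nik24]. We force ramification at a Steinberg prime by adding one toral prime, and we remove no primes.

**Proposition 4.1.** *For all large $a$ there is a rigid lift of level $a$ with the following properties. The size of $S'$ is bounded. The types belong to a finite set independent of $a$. At every Steinberg prime, the parameter $y$ has bounded valuation.*

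*Proof.* Start with the lift $\rho$ given by Propositions 3.13 and 3.14, and treat its Steinberg primes one at a time. Let $w$ be the next one.

Let $\ell_0$ be the bound of Lemma 3.12, and put $r=M+c+d+\ell_0+1$. Choose a power $h\ge n_0$ of $p$, independent of $a$, with $h-M\ge r+2b$. We also require that $h-M-b$ exceed the valuations of $y$ at the primes already treated. If $y_w\not\equiv0\pmod{t^{h+r}}$, there is nothing to do.

Otherwise, by Lemmas 3.2(3) and 3.3(1), the unramified cocycles in $Z(\mathbf y_w)/t^r$ form a free module of rank $d-1$ containing the coboundaries. Replace $L_{r,w}$ by the corresponding subgroup $L^-$. By the Greenberg–Wiles formula, the new dual Selmer group has length at least $r-d$. Its quotient by $\mathrm{Sel}_r^*$ is cyclic, of length at least $M+c+1$. So it contains a class $\psi$ with $t^{M+c}\psi\neq0$.

Fix $\lambda\in\mathcal T$ and put $H=d\lambda(1)$. The class $\psi$ is pinned. By Lemma 3.9, there is a new prime $w'$, split in $K(\mu_{p^a})$, with
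$$\rho(\sigma_{w'})=s_1,\qquad t^M\langle H,\psi(\sigma_{w'})\rangle\ne0\ \text{ in }\Lambda/t^r.\tag{4.1}$$
Declare $w'$ to be toral of type $h\lambda$, with point $(1,s_1)$. Since $\lambda(1+t)^h=\lambda(1+t^h)$, the lift $\rho\bmod t^h$ is admissible for the enlarged set. By (3.2), $L_{M,w'}$ is the unramified subgroup, so this lift is still rigid.

Proposition 3.14 gives a rigid lift $\rho'$ of level $a$. Write
$$\rho'\equiv(1+t^{h-M}\phi)\rho\pmod{t^{h-M+r}}.$$
Then $\phi(\tau_{w'})=t^MH$. By Lemma 3.3(2), $\phi$ satisfies $L_{r,v}$ at all the old places. If the new $y_w$ vanished modulo $t^{h+r}$, then $\phi$ would satisfy $L^-$ at $w$. Reciprocity against the multiples of $\psi$, together with (2.1), would then contradict (4.1).

So the new $y_w$ has bounded valuation. The valuations at the primes treated earlier are unchanged. ∎

**Remark 4.2.** At the Steinberg primes and the unmarked toral primes, the parameter $s$ is still congruent to $s_X$, respectively $s_1$, modulo $t^b$.

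### 4.2. Lifting to characteristic $0$

**Theorem 4.3.** *Let $F$ be any number field. For $v\in S$ let $R_v$ be a local condition and $u_v\in R_v$ a nonzerodivisor. Suppose that $\sum_{v\in S}(d_v-d)\ge0$. Then there are a finite set $Q$ of primes outside $S$, a finite extension $\mathcal O'/\mathcal O$, and a lift $\rho:\Gamma_{F,S\cup Q}\to G(\mathcal O')$ of $\overline\rho$ such that:*

1. *for $v\in S$, a $\widehat G(\mathcal O')$-conjugate of $\rho|_{\Gamma_v}$ is a point of $R_v$ at which $u_v\neq0$;*
2. *for $w\in Q$, the group $\rho(\Gamma_w)$ is abelian, $\rho(I_w)$ is a cyclic $p$-group of order dividing $q_w-1$, and $H^0(\Gamma_w,\rho(\mathfrak g)(1))=0$;*
3. *the Zariski closure of the image of $\rho$ contains $G^0$.*

*Proof.* **Step 1: preparations.** We first arrange (3.1). To do so, add to $S$ a suitable number of primes split in $K$. At each, impose the reduced condition of being unramified with $\operatorname{tr}\operatorname{Ad}\rho(\sigma_v)=d$. This equation is nonzero modulo $\varpi$, so it defines a local condition with $d_v=d-1$.

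The minimal primes of $(u_v)$ not containing $p$ have height one, so none is contained in a minimal prime of $(\varpi)$. We may thus replace $u_v$ by an element as in §3.1 whose zero locus in the generic fiber contains the original one.

Add to $S$ one more prime $v_0$ split in $K$, with the unramified condition. Take $u_{v_0}=\delta(\sigma_{v_0})$, where $\delta$ is the class function of Lemma A.3 for $q=q_{v_0}$. At the end, $v_0$ will belong to $Q$.

For each large $a$, let $\rho_a$ be the lift of Proposition 4.1, with set $S'_a$, and put $\Sigma_a=S'_a\setminus\{v_0\}$. After passing to a subsequence, the number of primes of each type is constant. We identify the sets $\Sigma_a$ with a single index set $\Sigma$. Let $n_{\rm St}$ be the number of Steinberg primes.

**Step 2: a presentation.** Let $\mathcal R_a$ represent lifts $\rho$ of $\overline\rho$ on $\Gamma_{F,S'_a}$ together with elements $g_v\in\widehat G$ for $v\in\Sigma$. Through the $g_v^{-1}\rho|_{\Gamma_v}g_v$, it is an algebra over $\mathcal R^{\rm loc}_a=\widehat\bigotimes_{v\in\Sigma}R_v^\square$.

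Consider the cone complex
$$C^i=C^i(\Gamma_{F,S'_a},\mathfrak g_1)\oplus\bigoplus_{v\in\Sigma}C^{i-1}(\Gamma_v,\mathfrak g_1).$$
The relative tangent space of $\mathcal R_a$ is $Z^1(C)$. The obstruction to lifting $(\rho,g_v)$ through a small extension, compatibly with given local lifts, lies in $H^2(C)$. So a minimal presentation has at most $h^2(C)$ relations, as in [CHT08, Lemma 2.2.11].

We have $H^0(C)=0$. Since $\Sigma$ omits the finite place $v_0$, Poitou–Tate duality gives $H^3(C)=0$. The Euler characteristic formulas then give $h^1(C)=h^2(C)$. This number is bounded, so we may assume that it is a constant $j$. Thus
$$\mathcal R_a=\mathcal R^{\rm loc}_a[[x_1,\dots,x_{j+d}]]/(f_{1,a},\dots,f_{j,a}).$$

**Step 3: deforming the local families.** Let $A$ be the power series ring over $\widehat\bigotimes_{v\in S\setminus\{v_0\}}R_v$ in the following variables:

- a variable $z$, and $x_1,\dots,x_{j+d}$;
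- the $d$ parameters of each toral or Steinberg prime;
- a variable $D_w$ for each Steinberg prime.

Each $R_v$ embeds in a finite free module over a Noether normalization $\mathcal O[[z_1,\dots,z_{d_v}]]$. By $\mathcal O$-flatness, the same is true of their completed tensor product. Hence $A$ is equidimensional, and (3.1) gives
$$\dim A=2+n_{\rm St}+j+e,\qquad e:=d(|\Sigma|+1).\tag{4.2}$$

At a toral prime, define a commuting pair in $\widehat G(A)$ by the formulas of §3.1 with $z$ in place of $t$. For a Steinberg prime, put
$$E_D(x)=\begin{pmatrix}\sqrt{1+x^2D}&x\\ xD&\sqrt{1+x^2D}\end{pmatrix}\in\mathrm{SL}_2,$$
and use the commuting pair
$$\sigma_w\mapsto g\,s\,\varphi_X(E_{D_w}(x))g^{-1},\qquad\tau_w\mapsto g\,\varphi_X(E_{D_w}(y))g^{-1}.$$
At $D_w=0$ this is the family of §3.1.

Let $\zeta=(1+z)^{p^{a-1}}$. Let $\mathcal J_a\subset A$ be the ideal generated by
$$1+\zeta+\dots+\zeta^{p-1},\qquad y_w^2D_w-\tfrac14(\zeta-\zeta^{-1})^2\quad(w\text{ Steinberg}).\tag{4.3}$$
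Modulo $\mathcal J_a$ we have $(1+z)^{p^a}=1$. Also, $E_{D_w}(y_w)$ has characteristic polynomial $(Y-\zeta)(Y-\zeta^{-1})$, which divides $Y^p-1$. So in every case the image of $\tau_w$ has order dividing $q_w-1$, and our pairs define representations of the groups $\Gamma_w$ over $A/\mathcal J_a$.

We obtain a map $\mathcal R_a^{\rm loc}[[x_1,\dots,x_{j+d}]]\to A/\mathcal J_a$. Lift the images of the $f_{i,a}$ to $A$, keeping their names, and put $\mathcal I_a=\mathcal J_a+(f_{1,a},\dots,f_{j,a})$. Then there is a map $\mathcal R_a\to A/\mathcal I_a$.

The data of $\rho_a$ define a local homomorphism $\xi_a:A\to\Lambda$ with
$$\xi_a(z)=t,\qquad\xi_a(D_w)=0,\qquad\xi_a(\mathcal I_a)\subset t^a\Lambda.$$
It is given on the local variables by the points $\mathbf y_v$, and on the $x_i$ by arbitrary lifts of their values modulo $t^a$.

**Step 4: passing to the limit.** For $\gamma\in\Gamma_K$, let $\widetilde\gamma\in\widehat G(A)$ be a lift of its image in $\widehat G(A/\mathcal I_a)$. Fix $d^2$ elements of $\widehat G_1$ whose adjoint images are linearly independent. Choose $\gamma_1,\dots,\gamma_{d^2}\in\Gamma_K$ mapping to them under $\rho_a$. Let $U_a\in A$ be the product of the following elements:

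- $z$, the $u_v$ for $v\in S\setminus\{v_0\}$, and $\delta(\widetilde\sigma_{v_0})$;
- the determinant of the $d^2$ vectors $\operatorname{Ad}\widetilde\gamma_i\in\operatorname{End}(\mathfrak g_A)$;
- $\prod_\beta(q_w\beta(s)-1)$, for each unmarked toral prime $w$;
- the determinant of $q_w\operatorname{Ad}\big(s\varphi_X(E_{D_w}(x))\big)-1$ on $\bigoplus_{\beta\ne\pm\alpha}\mathfrak u_\beta$, for each Steinberg prime $w$.

By §3.1 and Remark 4.2, $\xi_a(U_a)$ has bounded valuation.

The rings $A$ and $\Lambda$ are compact. After passing to a subsequence, the elements $f_{i,a}$, $U_a$, $\widetilde\sigma_{v_0}$, $\widetilde\tau_{v_0}$, the maps $\xi_a$ and the points $\mathbf y_v$ all converge. Call the first five limits $f_i$, $U$, $\sigma$, $\tau$ and $\xi$. Since $\zeta\to1$, the elements (4.3) converge to $p$ and $y_w^2D_w$. So the generators of $\mathcal I_a$ converge to those of
$$\mathcal I=\big(p,\ y_w^2D_w\ (w\text{ Steinberg}),\ f_1,\dots,f_j\big).$$

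The prime $\mathfrak p=\ker\xi$ contains $\mathcal I$, and $A/\mathfrak p=k[[z]]$. It does not contain $U$. By Proposition 4.1, it contains none of the $y_w$.

**Step 5: the ring $(A/\mathcal I)_{\mathfrak p}$ has dimension at most $e$.** Let $\mathfrak P\subset\mathfrak p$ be a minimal prime of $\mathcal I$, and put $B=A/\mathfrak P$. This is a domain of characteristic $p$, with three consequences:

- each map $R_v\to B$ factors through $\overline R_v$;
- $D_w=0$ in $B$, because $y_w\ne0$;
- $\tau=1$ in $B$, by Lemma A.3, since $\sigma\tau\sigma^{-1}=\tau^{q_{v_0}}$ holds modulo $\mathcal I$.

The height of $\mathfrak pB$ is at most the rank of the free $\Lambda$-module $\mathcal D=\operatorname{Hom}_\Lambda(\mathfrak pB/\mathfrak p^2B,\Lambda)$. This is the module of $k[[z]]$-derivations $B\to\Lambda$ at $\xi$.

Fix $r\geq M+b$, and take $a$ large in terms of $r$. For $\partial\in\mathcal D$, the homomorphism
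$$\xi+\varepsilon\partial:A\to(\Lambda/t^r)[\varepsilon]$$
kills $\mathcal I+\mathfrak m_A^{r+1}=\mathcal I_a+\mathfrak m_A^{r+1}$, and it lifts $\xi_a\bmod t^r$. It therefore gives a point of $\mathcal R_a$. This point consists of a cocycle $\phi\in Z^1(\Gamma_{F,S_a'},\mathfrak g_r)$ for $\rho_a$, and an element of $\mathfrak g_r^\Sigma$ which deforms the $g_v$.

The three consequences above, with Lemmas 3.2(1) and 3.3(1), show that $\phi$ satisfies $L_{r,v}$ at every place. So its class lies in $\mathrm{Sel}_r$.

Suppose that both the cocycle and the element of $\mathfrak g_r^\Sigma$ vanish. Then $\partial$ vanishes modulo $t^r$ on the $x_i$ and on the $R_v$. By $b$-smoothness, $t^b\partial$ vanishes modulo $t^r$ on the remaining variables. So the kernel of our map on $\mathcal D/t^r$ is killed by $t^b$, and
$$(r-b)\operatorname{rank}\mathcal D\le\ell(\mathrm{Sel}_r)+rd+rd|\Sigma|.$$
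By Lemma 3.12, $\ell(\mathrm{Sel}_r)$ is bounded independently of $r$ and $a$. Letting $r\to\infty$ gives $\operatorname{rank}\mathcal D\le e$.

**Step 6: perturbation.** By Step 5, we can add $e$ elements of $\mathfrak p$ to the generators of $\mathcal I$ so that $\mathfrak p$ is a minimal prime of the resulting ideal. By (4.2), this ideal is given by $\dim A-1$ generators. Lemma A.4 now shows that, for large $a$, there is a prime $\mathfrak q\supset\mathcal I_a$ with $\dim A/\mathfrak q=1$ and $U_a\notin\mathfrak q$.

In $A/\mathfrak q$ we have $(1+z)^{p^a}=1$ and $z\ne0$. So this domain has characteristic $0$, and its normalization is a finite extension $\mathcal O'$ of $\mathcal O$. The map $\mathcal R_a\to\mathcal O'$ gives a lift $\rho$. Let $Q$ consist of $v_0$ and the toral and Steinberg primes. Property (1) holds by construction.

The first two assertions of (2) follow from Step 3 and, at $v_0$, from Lemma A.3. For the third, we must show that $q_w^{-1}$ is not an eigenvalue of $\sigma_w$ on $\mathfrak g^{\tau_w}$.

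- At a marked prime, $1+z$ has order exactly $p^a$. So $\lambda(1+z)$ is regular for large $a$, and $\sigma_w$ acts trivially on $\mathfrak g^{\tau_w}$.
- At $v_0$ and at the unmarked toral primes, the assertion follows from $U_a\ne0$.
- At a Steinberg prime, we may take $g=1$. The condition $U_a\neq0$ handles the roots other than $\pm\alpha$. On $\mathfrak t\oplus\mathfrak u_\alpha\oplus\mathfrak u_{-\alpha}$, the $\tau_w$-invariants form the Lie algebra of a maximal torus containing the image of $\sigma_w$.

Finally, $U_a\ne0$ shows that the pro-$p$ group $\rho(\Gamma_K)$ acts absolutely irreducibly on $\mathfrak g$. So the Lie algebra of its Zariski closure is $0$ or $\mathfrak g$. In the first case $\rho(\Gamma_K)$ is a nontrivial finite $p$-group, and a nontrivial central element acts on $\mathfrak g$ by a scalar. This is impossible, since $G^0$ is adjoint and the only scalar automorphism of $\mathfrak g$ is the identity. This proves (3). ∎

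## 5. Lowering the level

We return to the groups $G$ of the introduction. By §2, Theorem 4.3 applies to lifts with multiplier $\mu$, with $d=\dim G^{\rm der}$ and with $G^{\rm der}$ in place of $G^0$ in (3).

**Lemma 5.1.** *Let $\rho$ be as in Theorem 4.3, and let $L/F$ be a finite Galois extension. There is a cyclic extension $F'/F$ of $p$-power degree greater than $1$, completely split at $S$ and linearly disjoint from $L$, such that $\rho|_{\Gamma_{F'}}$ is unramified outside $S$.*

*Proof.* Choose $n\geq 1$ such that $p^n$ kills all the groups $\rho(I_w)$ with $w\in Q$. Since $|\rho(I_w)|$ divides $q_w-1$, there is a character $\Gamma_w\to\mathbb Z/p^n$ whose restriction to inertia has order $|\rho(I_w)|$. Choose one more prime, unramified in $L$ and of norm $1$ modulo $p^n$, and a totally ramified character of order $p^n$ there.

As $p$ is odd, the Grunwald–Wang theorem gives a character $\Gamma_F\to\mathbb Z/p^n$ which has these local components and is trivial at $S$. Let $F'$ be the field it cuts out. The extra prime ensures linear disjointness from $L$. The $p$-part of tame inertia is procyclic, so the inertia groups of $F'$ above $Q$ lie in $\ker\rho$. ∎

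### 5.1. Proof of Theorem A

Let $f$ be the dimension of the flag variety. For finite $v\in S$, let $R_v$ be the reduced closure of $C_v$ in $\operatorname{Spec}R_v^{\square,\mu}$. It is stable under conjugation [BG19, Lemma 3.4.1].

We use the following result of Bellovin and Gee [BG19, Theorem A], due to Balaji [Bal12] in the potentially crystalline case; see also [FKP21, §4]. The generic fibers in Assumptions 1.1 are generically regular and equidimensional. Their dimension is $d$ if $v\nmid p$, and $d+[F_v:\mathbb Q_p]f$ if $v\mid p$. Choose $u_v\neq0$ in $R_v$ vanishing at the points of $C_v$ where this generic fiber is not regular.

At a real place take $R_v=R_v^{\square,\mu}$. It is formally smooth as $p$ is odd, and oddness gives $d_v=d-f$. Therefore
$$\sum_{v\in S}(d_v-d)=\sum_{v\mid p}[F_v:\mathbb Q_p]f-[F:\mathbb Q]f=0.$$
Apply Theorem 4.3. For $w\in Q$, local duality gives $H^2(\Gamma_w,\rho(\mathfrak g)[1/p])=0$, so $\rho$ is formally smooth at $w$. Lemma 5.1 provides $F'$, which is totally real because its degree is odd. ∎

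### 5.2. Proof of Theorem B

For each $v\in S$, let $R_v$ be the reduced closure of any component of $\operatorname{Spec}R_v^{\square,\mu}[1/p]$. The usual presentation of $R_v^{\square,\mu}$ and the local Euler characteristic formula give $d_v\ge d$ for finite $v\nmid p$, and $d_v\ge d(1+[F_v:\mathbb Q_p])$ for $v\mid p$. There are at most $[F:\mathbb Q]$ infinite places, and each has $d_v\ge0$. So $\sum_v(d_v-d)\ge0$, and Theorem 4.3 and Lemma 5.1 apply.

For $\mathrm{GL}_n$, local lifts to characteristic $0$ exist by [CHT08, §2.4.4] for $v\nmid p$, and by [EG23] for $v\mid p$. Since $p\nmid n$, they can be twisted to have determinant $\mu$. ∎

### 5.3. Proof of Theorem C

Let $\eta\in X_*(T)$ be the half sum of the positive coroots, and let $\kappa$ be the $p$-adic cyclotomic character. Take $F=\mathbb Q$, $S=\{p,\infty\}$ and $\overline\rho=\eta\circ\overline\kappa$. Since $-1$ lies in the Weyl group, the fixed space of $\eta(-1)$ on $\mathfrak g$ has the dimension of the flag variety [Yun14, §2.2]. So $\overline\rho$ is odd.

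The lift $\eta\circ\kappa$ is crystalline at $p$ with regular Hodge–Tate cocharacter. Let $C_p$ be the component of the crystalline lifting ring containing it. Apply Theorem A and restrict to $F'$. Varying $L$ in Lemma 5.1 gives infinitely many fields. ∎

## Appendix A. Lemmas

A *contraction* from a finite set $I$ to a finite set $I'$ is a family $(B_j)_{j\in I'}$ of disjoint nonempty subsets of $I$. Let $\mathrm{Pol}_i(I)$ be the $\mathbb F_p$-space with basis $x_J$, for $\emptyset\ne J\subset I$ with $|J|\le i$. A contraction sends $x_J$ to $0$ unless $J\subset\bigcup B_j$. In that case it sends $x_J$ to $x_{J'}$, where $J'=\{j:B_j\cap J\ne\emptyset\}$.

A functor $V$ from finite sets and contractions to finite abelian groups is *shrinkable* if, for each $I'$, there is an $I$ such that every element of $V(I)$ is killed by some contraction to $I'$.

**Lemma A.1.** *Subfunctors, quotients and extensions of shrinkable functors are shrinkable. For a finite $\mathbb F_p$-space $V_0$, the functors $V_0\otimes\mathrm{Pol}_i$ and $V_0\otimes\mathrm{Pol}_i\otimes\mathrm{Pol}_{i'}$ are shrinkable.*

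*Proof.* Subfunctors and quotients are clear, and for extensions we compose two contractions. We treat the last functor; the argument for the other is the same.

Order $I$, and consider an element $\sum a_{J,J'}\,x_J\otimes x_{J'}$. Color each nonempty $U\subset I$ with $|U|\le i+i'$ by the function $(J,J')\mapsto a_{J,J'}$ on pairs with union $U$, transported to $\{1,\dots,|U|\}$. The number of colors does not depend on $I$.

Fix $p^s>i+i'$. If $I$ is large, Ramsey's theorem gives a subset of size $p^s|I'|$ on which the color of $U$ depends only on $|U|$. Cut this subset into consecutive blocks $B_j$ of size $p^s$. The contribution of $U$ to the contracted element then depends only on the numbers $n_j=|U\cap B_j|$. The number of $U$ with given $n_j$ is $\prod_j\binom{p^s}{n_j}$, which is divisible by $p$. ∎

**Lemma A.2.** *There is an integer $c_0$ with the following property. Let $r\geq 1$, and let $\psi:\widehat G_1\to\mathfrak g_r$ be a continuous cocycle with $\psi(\lambda(1+t))\perp\mathfrak t$ for all $\lambda\in\mathcal T$. Then $t^{c_0}\psi$ is a coboundary.*

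*Proof.* Put $\mathbb K=k((t))$. We first show that a continuous cocycle $\psi:\widehat G_1\to\mathfrak g_{\mathbb K}$ satisfying the same condition is a coboundary.

Fix $\lambda\in\mathcal T$. As $\lambda(1+t)$ is regular, we can subtract a coboundary so that $\psi(\lambda(1+t))=0$. By commutativity, $\psi$ then restricts to a homomorphism $\theta:\widehat T(\Lambda)\to\mathfrak t_{\mathbb K}$. By hypothesis and continuity, $\theta$ kills $\nu(1+t)$ for every cocharacter $\nu$.

Fix a root $\alpha$, and put $f(x)=\psi(u_\alpha(x))$ for $x\in t\Lambda$. For $s\in\widehat T(\Lambda)$ and $\eta=\alpha(s)$, the relation $su_\alpha(x)=u_\alpha(\eta x)s$ gives
$$f(\eta x)=s\cdot f(x)+\eta x\,d\alpha(\theta(s))X_\alpha.\tag{A.1}$$
Every $\eta\in1+t\Lambda$ occurs here. Taking $s=\nu(1+t)$ with $\langle\alpha,\nu\rangle=0$ shows that
$$f=f_-X_{-\alpha}+f_0+f_+X_\alpha,$$
with $f_0$ valued in $\mathfrak t_{\mathbb K}$. We treat the three components in turn.

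The function $f_-$ is additive, and $f_-(\eta x)=\eta^{-1}f_-(x)$. Adding the cases $\eta=1+t$ and $\eta=1-t$ gives $f_-=0$.

Then $f_0$ is additive, and $f_0(\eta x)=f_0(x)$. So $f_0$ vanishes on $t^2\Lambda$.

Hence $f_+$ is additive on $t^2\Lambda$. Consider the elements $\eta\in\Lambda$ for which $f_+(\eta x)-\eta f_+(x)=\partial(\eta)x$ on $t^2\Lambda$, for some $\partial(\eta)\in\mathbb K$. They form a ring, on which $\partial$ is a derivation. By (A.1) this ring contains $1+t\Lambda$, so $\partial$ extends to $\mathbb K=\mathbb K^p(t)$. Taking $s=\alpha^\vee(1+t)$ gives $\partial t=0$, so $\partial=0$.

It follows that $d\alpha\circ\theta=0$ for all $\alpha$, whence $\theta=0$, and that each $f_+$ is linear on $t^2\Lambda$.

So $\psi|_{\widehat G_2}$ is the restriction of a morphism from the big cell to $\mathfrak g_{\mathbb K}$. Since $\widehat G_2$ is Zariski dense, $g\mapsto(\psi(g),g)$ is a rational homomorphism to $\mathfrak g\rtimes G^0$, and thus a homomorphism of algebraic groups. The algebraic cohomology group $H^1(G^0,\mathfrak g)$ vanishes, because $\mathfrak g$ is an irreducible Weyl module [Jan03, II.4.13]. So $\psi$ is a coboundary on $\widehat G_2$. As $\mathfrak g_{\mathbb K}$ has no $\widehat G_2$-invariants, $\psi$ is a coboundary on $\widehat G_1$.

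We now pass to finite coefficients. The pro-$p$ group $\widehat G_1$ is finitely generated. A cocycle is determined by its values on generators. The group relations and the hypothesis are $\Lambda$-linear equations in these values, independent of the coefficients. So there is a finitely generated $\Lambda$-module $Y$ such that, for $L=\Lambda/t^r$ or $L=\mathbb K$, the cocycles in question with values in $\mathfrak g\otimes L$ form $\operatorname{Hom}_\Lambda(Y,L)$.

The coboundary map is induced by a map $\pi:Y\to\mathfrak g_\Lambda^\vee$. We have shown that $\pi\otimes\mathbb K$ is injective. Hence $\pi'\pi=t^{c_0}$ for some $\pi':\mathfrak g_\Lambda^\vee\to Y$ and some $c_0$. Then $t^{c_0}\psi=(\psi\pi')\pi$ is a coboundary. ∎

**Lemma A.3.** *Let $q>1$ be an integer congruent to $1$ modulo $p$. For $\sigma\in G^0$, put*
$$P_\sigma(Y)=\frac{\det(Y-\operatorname{Ad}\sigma)}{(Y-1)^{\dim T}},\qquad\delta(\sigma)=P_\sigma(q)\cdot\operatorname{disc}\big((Y-1)P_{\sigma^p}(Y)\big).$$
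*The function $\delta$ is nonzero modulo $\varpi$. Let $B$ be a complete Noetherian local $\mathcal O$-domain with residue characteristic $p$. Let $\sigma,\tau\in\widehat G(B)$ satisfy $\sigma\tau\sigma^{-1}=\tau^q$ and $\delta(\sigma)\ne0$. Then $\tau^{q-1}=1$, and $\tau=1$ if $B$ has characteristic $p$.*

*Proof.* The first assertion holds because the roots are distinct nontrivial characters of $T$. The condition $\delta(\sigma)\neq0$ makes $\sigma$ regular semisimple.

The eigenvalues of $\operatorname{Ad}\tau$ are permuted by the $q$-th power map and reduce to $1$. So they are $p$-power roots of unity, and some $\tau^{p^i}$ is unipotent. In characteristic $0$, its logarithm lies in the $q$-eigenspace of $\operatorname{Ad}\sigma$, which is zero. Thus $\tau$ has finite $p$-power order in either characteristic.

In characteristic $p$, the unipotent element $\tau$ commutes with some $\sigma^{p^j}$. The root spaces of $\sigma$ are one-dimensional eigenspaces of $\sigma^{p^j}$, so $\tau$ acts trivially on them. They generate $\mathfrak g$, so $\tau=1$.

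In characteristic $0$, $\operatorname{Ad}\sigma$ permutes the eigenspaces of $\operatorname{Ad}\tau$ in cycles of $p$-power length. A nontrivial cycle would give two distinct eigenvalues of $\operatorname{Ad}\sigma$ with the same $p$-th power, contrary to $\delta(\sigma)\neq0$. So $\sigma$ commutes with $\tau$. ∎

**Lemma A.4.** *Let $(A,\mathfrak m)$ be an equidimensional complete Noetherian local ring of dimension $n+1$. Let $\mathfrak p$ be a minimal prime of $(f_1,\dots,f_n)$ with $\dim A/\mathfrak p=1$, and let $u\in\mathfrak m\setminus\mathfrak p$. If the $f_i'$ and $u'$ are sufficiently close to the $f_i$ and $u$ in the $\mathfrak m$-adic topology, then there is a prime $\mathfrak q\supset(f_1',\dots,f_n')$ with $\dim A/\mathfrak q=1$ and $u'\notin\mathfrak q$.*

*Proof.* Dividing by a minimal prime contained in $\mathfrak p$, we may assume that $A$ is a domain. Then $\mathfrak p$ has height $n$. Multiplying $u$ and $u'$ by a fixed element outside $\mathfrak p$, we may assume that $u$ lies in all other minimal primes of $(f_1,\dots,f_n)$. So $(u\mathfrak p)^l\subset(f_1,\dots,f_n)$ for some $l$.

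Put $F_i=f_i/u^{l+1}$ and $A_1=A[F_1,\dots,F_n]\subset A[1/u]$. The map $A[1/u]\to(A/\mathfrak p)[1/u]$ sends $A_1$ onto $A/\mathfrak p$, with kernel of height $n$. So $(\mathfrak m,F_1,\dots,F_n)$ is a maximal ideal of $A_1$, and the localization $B$ at this ideal has dimension at least $n+1$.

We have $\mathfrak p^l\subset uB$. Since $\mathfrak p+uA$ is $\mathfrak m$-primary, $\mathfrak m^s\subset uB$ for some $s$. In particular, $(u,F_1,\dots,F_n)$ is primary to the maximal ideal of $B$.

Suppose that $f_i'\equiv f_i$ and $u'\equiv u$ modulo $\mathfrak m^{s(l+2)}$. Then $F_i'=f_i'/u^{l+1}$ lies in $F_i+uB$, and $u'\in uB^\times$. By Krull's height theorem, a minimal prime of $(F_1',\dots,F_n')B$ is not maximal. It therefore contains neither $u$ nor $u'$. Its contraction to $A$ contains the $f_i'$ and not $u'$. Enlarge this contraction to a prime $\mathfrak q$ which is maximal among those not containing $u'$. Then $\dim A/\mathfrak q=1$. ∎

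## References

- [Bal12] S. Balaji, *G-valued potentially semi-stable deformation rings*, thesis, University of Chicago, 2012.
- [BG19] R. Bellovin, T. Gee, *G-valued local deformation rings and global lifts*, Algebra Number Theory 13 (2019).
- [BLGGT14] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).
- [CHT08] L. Clozel, M. Harris, R. Taylor, *Automorphy for some l-adic lifts of automorphic mod l Galois representations*, Publ. Math. IHÉS 108 (2008).
- [EG23] M. Emerton, T. Gee, *Moduli stacks of étale (φ,Γ)-modules and the existence of crystalline lifts*, Ann. of Math. Studies 215, 2023.
- [EGPZ26] M. Emerton, T. Gee, L. Pan, X. Zhu, *Prescribed lifts of 2-dimensional representations*, arXiv:2606.25485.
- [FKP21] N. Fakhruddin, C. Khare, S. Patrikis, *Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations*, Duke Math. J. 170 (2021).
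- [FKP22] N. Fakhruddin, C. Khare, S. Patrikis, *Lifting and automorphy of reducible mod p Galois representations over global fields*, Invent. Math. 228 (2022).
- [HR08] S. Hamblen, R. Ramakrishna, *Deformations of certain reducible Galois representations, II*, Amer. J. Math. 130 (2008).
- [ILO14] L. Illusie, Y. Laszlo, F. Orgogozo (eds.), *Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents*, Astérisque 363–364, 2014.
- [Jan03] J. C. Jantzen, *Representations of algebraic groups*, 2nd ed., AMS, 2003.
- [KLR05] C. Khare, M. Larsen, R. Ramakrishna, *Constructing semisimple p-adic Galois representations with prescribed properties*, Amer. J. Math. 127 (2005).
- [KR03] C. Khare, R. Ramakrishna, *Finiteness of Selmer groups and deformation rings*, Invent. Math. 154 (2003).
- [KW09] C. Khare, J.-P. Wintenberger, *On Serre's conjecture for 2-dimensional mod p representations of* $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$, Ann. of Math. 169 (2009).
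- [Luo26a] Y. Luo, *Lifting mod p Galois representations over global fields*, arXiv:2612.44356.
- [Luo26b] Y. Luo, *Lifting mod p Galois representations over global fields with prescribed ramification*, arXiv:2612.37126.
- [Nik24] S. Nikoloski, *Forcing ramification in the relative deformation method*, arXiv:2410.03903.
- [NSW08] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of number fields*, 2nd ed., Springer, 2008.
- [Pan22] L. Pan, *The Fontaine–Mazur conjecture in the residually reducible case*, J. Amer. Math. Soc. 35 (2022).
- [Pat16] S. Patrikis, *Deformations of Galois representations and exceptional monodromy*, Invent. Math. 205 (2016).
- [Pat17] S. Patrikis, *Deformations of Galois representations and exceptional monodromy, II: raising the level*, Math. Ann. 368 (2017).
- [Ram99] R. Ramakrishna, *Lifting Galois representations*, Invent. Math. 138 (1999).
- [Ram02] R. Ramakrishna, *Deforming Galois representations and the conjectures of Serre and Fontaine–Mazur*, Ann. of Math. 156 (2002).
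- [SW99] C. Skinner, A. Wiles, *Residually reducible representations and modular forms*, Publ. Math. IHÉS 89 (1999).
- [SW01] C. Skinner, A. Wiles, *Base change and a problem of Serre*, Duke Math. J. 107 (2001).
- [Tay08] R. Taylor, *Automorphy for some l-adic lifts of automorphic mod l Galois representations. II*, Publ. Math. IHÉS 108 (2008).
- [Yun14] Z. Yun, *Motives with exceptional Galois groups and the inverse Galois problem*, Invent. Math. 196 (2014).
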